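\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[left=3cm, right=3cm, bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tmu}{\tilde{\mu}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\title[Virtual classification of dense representations]{Connected sums and the virtual classification of dense surface group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

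\begin{abstract}
We classify the representations of closed surface groups with dense image in a connected simple linear Lie group $G$, up to finite covers and mapping class group orbit closure. The only invariant is the Toledo invariant divided by the Euler characteristic, so there is none when $G$ is not Hermitian. On a suitable finite cover, every dense representation lies in an open set on which the mapping class group acts minimally, and also ergodically when $G$ has a compact Cartan subgroup. This gives a virtual form of W.~Goldman's conjecture in arbitrary rank. The proof is a gluing construction over connected sums which uses a number of trivial handles independent of the genus. As an application, we obtain a discreteness criterion in terms of the $L^2$-norm of the Higgs field.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected linear Lie group with simple Lie algebra $\g$, and let $\Sigma$ be a closed oriented surface of genus $g\ge 2$. The mapping class group $\Mod(\Sigma)$ acts on the space of conjugacy classes
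\[\Hom(\pi_1(\Sigma),G)/G.\]
The action preserves the characteristic class $o(\rho)\in\pi_1(G)$ of the flat bundle of a representation $\rho$. When $G$ is of Hermitian type, this class modulo torsion is the Toledo invariant $T(\rho)$. For all other $G$ the group $\pi_1(G)$ is finite and we put $T=0$.

A Zariski dense subgroup of $G$, viewed as a real group, is either discrete or dense. Discrete representations can carry invariants much finer than $T$. For $G=\mathrm{Sp}(4,\R)$, P.~Gothen \cite{Gothen} showed that those with maximal Toledo invariant form $3\cdot 2^{2g}+2g-4$ components, and the degree which distinguishes the $2g-3$ exceptional ones survives in every finite cover. O.~Guichard and A.~Wienhard \cite{GW} constructed model representations in these components by amalgamation. G.~Kydonakis \cite{Kydonakis} gave a Higgs bundle construction over a connected sum of Riemann surfaces, in which the component is read off from an additivity formula for the degree.

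In this article we use connected sums and additivity on the other side of the dichotomy. Call a representation \emph{dense} if its image is dense in $G$. For $G=\mathrm{PSL}(2,\R)$, W.~Goldman \cite{Goldman06} conjectured that $\Mod(\Sigma)$ acts ergodically on the non-Fuchsian components, where almost every representation is dense. In genus $2$ this problem was treated by J.~March\'e and M.~Wolff \cite{MW}; see \cite{Lin}, \cite{Wan} for recent progress in higher genus and \cite{CMS} for a survey. For compact $G$, ergodicity is due to Goldman \cite{Goldman97} and to D.~Pickrell and E.~Xia \cite{PX}. In higher rank, however, N.~Tholozan and T.~Wang \cite{TW} found domains of discontinuity which contain non-discrete representations. On a fixed surface, therefore, non-discreteness does not force chaotic dynamics.

Our main result is that the picture predicted by Goldman holds for every $G$, and for every single dense representation, once finite covers are allowed.

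\begin{theorem}[Theorem \ref{main}]\label{intro_main}
Let $\rho_i:\pi_1(\Sigma_i)\to G$, $i=1,2$, be dense representations of closed oriented surfaces of genus at least $2$. The following are equivalent:
\begin{enumerate}
\item $T(\rho_1)/\chi(\Sigma_1)=T(\rho_2)/\chi(\Sigma_2)$.
\item There are orientation preserving finite coverings $\Sigma'\to\Sigma_1$ and $\Sigma'\to\Sigma_2$ such that the pullbacks of $\rho_1$ and $\rho_2$ have the same $\Mod(\Sigma')$-orbit closure.
\end{enumerate}
In this case, the coverings can be chosen so that both pullbacks lie in the interior of this orbit closure.
\end{theorem}

For instance, any two dense representations into $\mathrm{PSL}(2,\mathbb{C})$, or any two into $\mathrm{SL}(n,\R)$ with $n\ge3$, virtually have the same orbit closure. The theorem is an analogue for dense representations of the Ehrenpreis conjecture, proved by J.~Kahn and V.~Markovi\'c \cite{KM} for Fuchsian ones. Here a single cover serves for all degrees of approximation.

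The orbit closures can be described explicitly. We say that a representation \emph{has $k$ trivial handles} if it is trivial on an embedded subsurface of genus $k$ with one boundary component.

\begin{theorem}[Theorems \ref{minimal} and \ref{virtual}]\label{intro_omega}
There is an integer $k=k(G)$ with the following property. For $\zeta\in\pi_1(G)$, let $\Omega(\Sigma,\zeta)$ be the set of representations of class $\zeta$ whose orbit closure contains a dense representation with $k$ trivial handles. Then:
\begin{enumerate}
\item $\Omega(\Sigma,\zeta)$ is open, and every $\Mod(\Sigma)$-orbit in it is dense in it.
\item If $G$ has a compact Cartan subgroup, in particular if $G$ is Hermitian, the action on $\Omega(\Sigma,\zeta)$ is ergodic for the symplectic measure.
\item A representation is dense if and only if its pullback to some finite cover $\Sigma'$ lies in one of the sets $\Omega(\Sigma',\zeta)$.
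\end{enumerate}
\end{theorem}

The closest earlier results are of two kinds. T.~Gelander and Y.~Minsky \cite{GM} proved minimality and ergodicity of $\Aut(F_n)$ on redundant representations of a free group, and our use of a dense part of the representation to move the rest comes from there; see also \cite{CDM} for compact targets. For a discrete target group, C.~Livingston \cite{Livingston} and N.~Dunfield and W.~Thurston \cite{DT} classified surjections from surface groups by their second homology class after adding trivial handles. We borrow from them the technique of sliding a handle.

Three difficulties remain. First, mapping classes preserve the class of $\rho$ in the second homology of $G$ made discrete, and we must show that passing to the closure erases all of it except $o(\rho)$. We do so by realizing Goldman's twist flows as limits of mapping classes with the help of one trivial handle. Second, when the Toledo invariant is close to maximal, only a small proportion of the handles can be trivial. We therefore prove that a number of trivial handles \emph{independent of the genus} suffices, by converting the representation, one handle at a time, into a model built from a Fuchsian representation. Third, a faithful representation has no trivial handle on any cover, only almost trivial ones. A contraction argument corrects these to exactly trivial handles.

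Theorem \ref{intro_omega} has a consequence for Higgs bundles. Let $\mathcal{E}(\rho)$ be the infimum of the energy of $\rho$-equivariant maps to the symmetric space of $G$, taken over all complex structures on $\Sigma$. For reductive $\rho$ this is, up to a constant, the infimum of $\|\Phi\|^2_{L^2}$ for the Higgs field $\Phi$ of $\rho$. We normalize so that the topological lower bound reads $\mathcal{E}(\rho)\ge|T(\rho)|$.

\begin{corollary}[Corollary \ref{energy}]
Every dense representation satisfies $\mathcal{E}=|T|$ on some finite cover. Hence a Zariski dense representation with $\mathcal{E}>|T|$ on every finite cover has discrete image.
\end{corollary}

All the covers above depend on the representations. In particular, we do not settle Goldman's conjecture on a fixed surface.

Section 2 fixes notation and recalls known facts. Sections 3 and 4 develop the moves on a connected sum and prove the bounded stabilization theorem. Section 5 contains the correction of almost trivial handles. These results are combined in Section 6 to prove the classification, and Section 7 gives the application to Higgs fields.

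\section{Surface group representations and the Toledo invariant}

\subsection{Tuples and mapping classes}
A \emph{handle} is a pair $(a,b)\in G^2$. A \emph{tuple} of length $|u|=n$ is a string of handles $u=(a_1,b_1)\cdots(a_n,b_n)\in G^{2n}$. We write concatenation as a product, $\emptyset$ for the empty tuple, and $t=(1,1)$ for the trivial handle. With $[a,b]=aba^{-1}b^{-1}$, put
\[\mu(u)=[a_1,b_1]\cdots[a_n,b_n]\in G.\]
The same product, computed with lifts to the universal cover $\tilde G$, is denoted by $\tmu(u)$. The \emph{reverse} $\bar u=(b_n,a_n)\cdots(b_1,a_1)$ satisfies $\tmu(\bar u)=\tmu(u)^{-1}$.

A tuple $p$ is \emph{closed} if $\mu(p)=1$, and its \emph{class} is then $\tmu(p)\in\pi_1(G)$. The set $R_n$ of closed tuples of length $n$ is the space of representations of the genus $n$ surface group, and the class is $o$. Concatenating closed tuples corresponds to taking a connected sum. The set $R_n$ is semialgebraic, so it has finitely many components, and these are path connected. A tuple of the form $(1,d_1)\cdots(1,d_n)$ is called a \emph{handlebody tuple}.

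Let $\Mod_n$ be the group of automorphisms of the free group $F_{2n}$ on the letters $a_i,b_i$ which fix $\prod[a_i,b_i]$. It is the mapping class group of the genus $n$ surface with one boundary component, and it surjects onto the group $\Aut^+$ of orientation preserving automorphisms of the closed surface group \cite{FM}. It acts on $G^{2n}$ and preserves $\tmu$. A direct computation shows that the following substitutions are mapping classes, where $w=ba^{-1}b^{-1}c$:
\begin{align}
(a,b)&\mapsto(a,ba),\label{twist}\\
(a,b)&\mapsto(aba^{-1},a^{-1}),\label{rot}\\
u\,v&\mapsto\big(\mu(u)v\mu(u)^{-1}\big)\,u,\label{swap}\\
(a,b)(c,d)&\mapsto(a,wba)(wcw^{-1},dw^{-1}),\label{basic_slide}\\
(a,b)(c,d)&\mapsto(awa^{-1},ada^{-1})(a,db).\label{split}
\end{align}
In (\ref{swap}), $u$ and $v$ are tuples and the conjugation is applied to each entry. By (\ref{swap}), a closed block of a tuple can be moved to any position without changing any entry. We will do this without comment.

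\subsection{Dense tuples}\label{dense_tuples}
A tuple is \emph{dense} if its entries generate a dense subgroup of $G$.

\begin{theorem}[Theorem 2.1 in \cite{BG}]\label{BG}
Let $H$ be a connected Lie group with perfect Lie algebra $\mathfrak{h}$. There is an open neighborhood of the identity, on which $\log$ is defined, such that finitely many of its elements generate a dense subgroup of $H$ whenever their logarithms generate $\mathfrak{h}$.
\end{theorem}

In particular, being dense is an open condition. Put $m=\dim G$ and fix a dense handlebody tuple
\[\kappa=(1,x_1)\cdots(1,x_m).\]
By Theorem \ref{BG}, such tuples exist arbitrarily close to $t^m$.

Let $B$ be the Killing form. The image of $d\mu$ at a tuple, in the right trivialization, is the $B$-orthogonal complement of the centralizer of its entries \cite[\S3.7]{Goldman84}. Thus $\mu$ is a submersion at every dense tuple. At a dense closed tuple $\rho$, the space $R_n$ is smooth. Its tangent space consists of the cocycles $\eta$, which satisfy $\eta(\gamma\gamma')=\eta(\gamma)+\Ad\rho(\gamma)\eta(\gamma')$. The quotient by $G$ has tangent space $H^1(\pi_1(\Sigma),\g)$ and carries Goldman's symplectic form $\omega$.

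The $\Aut^+$-orbit closure of a dense representation is invariant under conjugation by $G$, because inner automorphisms act by conjugating with elements of the image. We may therefore study $\Mod(\Sigma)$-orbit closures of dense representations as $\Mod_g$-orbit closures in $R_g$.

\begin{lemma}\label{width}
There is an integer $\ell$ such that $\mu:G^{2\ell}\to G$ is surjective.
\end{lemma}

\begin{proof}
Write $G=KAN$. The set $\mu(G^{2m})$ is a neighborhood of the identity and is invariant under conjugation, so it contains all conjugates of elements of $N$. A bounded power of it contains the compact connected group $K$. Finally, every element of $A$ is a product of boundedly many conjugates of elements of $N$, as one sees in the images of $\mathrm{SL}(2,\R)$ attached to the simple restricted roots.
\end{proof}

\subsection{Toledo invariant and model tuples}\label{models}
Suppose that $G$ is Hermitian. Then $\pi_1(G)$ is finitely generated of rank one, and $T=\tau\circ o$ for a homomorphism $\tau:\pi_1(G)\to\R$ with finite kernel. We normalize $\tau$ so that the Milnor--Wood inequality reads
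\begin{equation}\label{MW}
|\tau(\tmu(p))|\le 2|p|-2
\end{equation}
for all nonempty closed tuples $p$. Equality is attained by Fuchsian representations composed with the homomorphism $\iota:\mathrm{SL}(2,\R)\to G$ of a diagonal holomorphic disk; see \cite{BIW}.

Take a closed hyperbolic surface of genus $2$, glued from two one-holed tori along a geodesic, and let $e\,e'$ be its holonomy tuple in $\mathrm{SL}(2,\R)$. Insert along this geodesic a hyperbolic two-holed torus with matching boundary lengths. The holonomy of the resulting surface has the form $e''(heh^{-1})e'$, for a handle $e''$ and some $h\in\mathrm{SL}(2,\R)$. The classes of these two closed tuples are a generator of $\pi_1(\mathrm{SL}(2,\R))$ and its square.

Set $f_1=ee'$. We obtain $f_{j+1}$ from $f_j$ by replacing the last but one handle, which is the conjugate of $e$ by $h^{j-1}$, with the conjugate of $e''(heh^{-1})$ by $h^{j-1}$. Each replacement multiplies the class by the generator. Put $f_0=\emptyset$ and $f_{-j}=\bar f_j$, and regard these as tuples in $G$ through $\iota$. Then
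\[\tmu(f_j)=\zeta_0^{\,j},\qquad |f_j|\le|j|+1,\]
for an element $\zeta_0\in\pi_1(G)$ with $\tau(\zeta_0)=2$. For $j\ne0$, the tuple $f_j$ comes from a Fuchsian representation.

If $G$ is not Hermitian, we put $\tau=0$ and $\zeta_0=1$, and use only $j=0$.

The subgroup $\langle\zeta_0\rangle$ has finite index in $\pi_1(G)$. Since $\tilde G$ is perfect, we can choose closed tuples $r_1=\emptyset,r_2,\dots,r_\nu$ whose classes represent its cosets.

\begin{definition}
The \emph{model tuple} $q_\zeta$ of $\zeta\in\pi_1(G)$ is the unique tuple $r_if_j$ of class $\zeta$.
\end{definition}

Note that $q_1=\emptyset$, and that for a constant $C$ depending only on $G$,
\begin{equation}\label{model_length}
|q_\zeta|\le\tfrac12|\tau(\zeta)|+C.
\end{equation}

\section{Moves on a connected sum}

For tuples of the same length $n$, write $u\sim v$ if they have the same $\Mod_n$-orbit closure in $G^{2n}$. This implies $wuw'\sim wvw'$ for all tuples $w,w'$. In this section we collect the deformations that can be realized within an orbit closure when a dense block and a few trivial handles are available.

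\subsection{Sliding a handle}

\begin{lemma}\label{slide}
For every $\gamma\in F_{2n}$ there is a mapping class $S_\gamma\in\Mod_{n+1}$ of the form
\[u\,(c,d)\mapsto u'\,(\hat\gamma^{-1}c\hat\gamma,\,d\hat\gamma),\]
where the words $u'$ and $\hat\gamma$ reduce to $u$ and $\gamma$ when the letter $c$ is set equal to $1$. Consequently, if $u$ is dense, then $u\,(1,d)\sim u\,t$ for every $d\in G$.
\end{lemma}

\begin{proof}
The words $\gamma$ for which $S_\gamma$ exists form a subgroup of $F_{2n}$. It is invariant under $\Mod_n$, as one sees by conjugating $S_\gamma$. By (\ref{basic_slide}) it contains $b_na_nb_n^{-1}$. By (\ref{rot}) and (\ref{twist}) it then contains $b_n$ and $b_na_n$, and by (\ref{swap}) it contains all the letters. The last statement follows since the values $\gamma(u)$ are dense in $G$.
\end{proof}

\subsection{Stable equivalence}

\begin{definition}
For tuples $u,v$ of length at most $n$, write $u\approx_n v$ if
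\[\kappa\,u\,t^{\,n-|u|}\sim\kappa\,v\,t^{\,n-|v|}.\]
\end{definition}

For fixed $n$ this is an equivalence relation, so any number of such steps can be composed without increasing $n$. Moreover, $u\approx_nv$ implies $u\approx_{n+1}v$ and $wuw'\approx_{n+|w|+|w'|}wvw'$.

\begin{lemma}\label{moves}
The following hold.
\begin{enumerate}
\item A handlebody tuple $p$ satisfies $p\approx_{|p|}\emptyset$.
\item For any tuple $u$, the tuple $u\bar u$ lies in the orbit of a handlebody tuple.
\item If $p$ is closed and $h\in G$ is close to the identity, then $p\approx_{|p|+2m}hph^{-1}$.
\item If $b=\exp X$, then $(a\exp(sX),b)\approx_2(a,b)$ for all $a\in G$ and $s\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{slide}, since $\kappa$ is dense. We next record the case $w=1$ of (\ref{split}):
\begin{equation}\label{split_one}
(a,b)(bab^{-1},d)\mapsto(1,ada^{-1})(a,db).
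\end{equation}

For (2), apply (\ref{rot}) to the second handle of $(a,b)(b,a)$ to get $(a,b)(bab^{-1},b^{-1})$. By (\ref{split_one}) and (\ref{rot}), this becomes $(1,ab^{-1}a^{-1})(1,a^{-1})$. In $u\bar u$, treat the two middle handles in this way, move them aside, and repeat.

For (3), choose $u$ of length $m$ with $\mu(u)=h$. By (\ref{swap}) we have $p\,u\bar u\sim u\,p\,\bar u\sim(hph^{-1})\,u\bar u$, and we conclude by (1) and (2).

For (4), we first show that
\begin{equation}\label{torus}
(\exp(rX),\exp(sX))\approx_1\emptyset\qquad\text{for all }r,s\in\R.
\end{equation}
The moves (\ref{twist}) and (\ref{rot}) act on $(r,s)$ through generators of $\mathrm{SL}(2,\Z)$. By the Euclidean algorithm, the closure of every $\mathrm{SL}(2,\Z)$-orbit in $\R^2$ meets the line $r=0$. Conversely, the orbits of the points of this line have dense union in $\R^2$. On this line (\ref{torus}) holds by (1), and the two observations give the two inclusions of orbit closures.

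Now put $z=\exp(sX)$. The move (\ref{rot}) sends $(a,b)$ to $(a',b')=(aba^{-1},a^{-1})$ and sends $(az,b)$ to $(a',z^{-1}b')$. Since $b'a'b'^{-1}=b$, relations (\ref{torus}) and (\ref{split_one}) give
\[(a',b')\approx_2(a',b')(b,z^{-1})\approx_2(a',z^{-1}b').\qedhere\]
\end{proof}

\subsection{Twist flows}\label{flows}
Fix a neighborhood $U$ of $1\in G$ on which $\log$ is a diffeomorphism. On the tuples whose last entry $b_n$ lies in $U$, consider the flow
\[a_n\mapsto a_n\exp(s\log b_n),\]
which leaves the other entries and $\mu$ unchanged. Let $\varphi\in\Mod_n$, and let $\beta\in F_{2n}$ be the word giving the last entry of $\varphi(u)$. Conjugating the flow by $\varphi$ gives the \emph{twist flow along $\beta$}. By Lemma \ref{moves}(4), it preserves the classes of $\approx_{n+1}$. At a dense closed tuple $\rho$, its generator $\xi_\beta$ satisfies Goldman's duality formula \cite[\S\S3--4]{Goldman86}
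\begin{equation}\label{duality}
\omega(\xi_\beta,\eta)=\pm B\big(\eta(\beta),\log\rho(\beta)\big)
\end{equation}
for every cocycle $\eta$. We will show that these generators span as soon as there is one trivial handle.

\begin{lemma}\label{cocycle}
Let $F$ be a finitely generated group, let $\rho:F\to G$ have dense image, and let $\eta:F\to\g$ be a cocycle which is not a coboundary. Then $(\eta,\rho):F\to\g\rtimes G$ has dense image.
\end{lemma}

\begin{proof}
Since $G$ is connected and $\rho(F)$ is dense, $F$ is generated by the preimage of any neighborhood of the identity. Choose generators $\gamma_1,\dots,\gamma_r$ of $F$ such that the $\rho(\gamma_i)$ are close to $1$ and their logarithms span $\g$. After rescaling $\eta$, the elements $(\eta,\rho)(\gamma_i)$ lie in the neighborhood given by Theorem \ref{BG} for $\g\rtimes G$.

Their logarithms generate a subalgebra $\mathfrak{l}$ which projects onto $\g$. Its intersection with the abelian ideal is a $\g$-submodule, hence zero or the whole ideal. In the first case, $\mathfrak{l}$ is the graph of a derivation of $\g$, which is inner. The image of $F$ then lies in a conjugate of $G$, so $\eta$ is a coboundary. Thus we are in the second case, and Theorem \ref{BG} applies.
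\end{proof}

\begin{proposition}\label{span}
Let $\rho=p\,t$ with $p$ closed and dense, and let $O\subset U$ be open and nonempty. Then $H^1(\pi_1(\Sigma),\g)$ is spanned by generators $\xi_\beta$ of twist flows such that $\rho(\beta)\in O$ and such that evaluation at $\beta$, as a map $R_{|p|+1}\to G$, is a submersion at $\rho$.
\end{proposition}

\begin{proof}
Let $c,d$ be the letters of the last handle and let $F$ be the free group on the other letters. Let $\gamma\in F$ satisfy $\rho(\gamma)\in O$. The mapping class $S_\gamma$ has last entry $d\hat\gamma$, and if we follow it by (\ref{twist}) the last entry becomes $dc\hat\gamma$. On the closed tuple $p\,(1,d)$ both words take the value $d\rho(\gamma)$, so both have the two required properties.

Suppose that a cocycle $\eta$ is $\omega$-orthogonal to all the corresponding generators. Since $\eta(dc\hat\gamma)-\eta(d\hat\gamma)=\eta(c)$, formula (\ref{duality}) gives $B(\eta(c),\log\rho(\gamma))=0$. The values $\rho(\gamma)$ are dense in $O$, so $\eta(c)=0$. Hence $(\eta,\rho)$ kills the normal closure of $c$, and $\eta(d\hat\gamma)=\eta(d)+\eta(\gamma)$. We obtain
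\begin{equation}\label{orth}
B\big(\eta(d)+\eta(\gamma),\log\rho(\gamma)\big)=0\qquad\text{whenever }\gamma\in F\text{ and }\rho(\gamma)\in O.
\end{equation}
Therefore $(\eta,\rho)(F)$ is not dense, and $\eta|_F$ is a coboundary by Lemma \ref{cocycle}. Subtracting this coboundary, which vanishes on $c$, we may assume that $\eta|_F=0$. Then (\ref{orth}) gives $\eta(d)=0$, so $\eta=0$. The proposition follows because $\omega$ is non-degenerate.
\end{proof}

\section{Stabilization by a bounded number of handles}

\subsection{Tuples of bounded length}

\begin{lemma}\label{component}
If $p$ and $p'$ lie in the same component of $R_n$, then $p\approx_{3n+3m}p'$.
\end{lemma}

\begin{proof}
By Proposition \ref{span} and the inverse function theorem, compositions of twist flows and small conjugations, applied to $\kappa t^{2n}$, fill a neighborhood $\mathcal{N}$ of this point in $R_{2n+m}$. By Lemma \ref{moves}, every $q\in\mathcal{N}$ satisfies $q\approx_{2n+3m}\emptyset$.

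Let $p\in R_n$. Since $\kappa p\bar p\sim\kappa t^{2n}$, some mapping class sends $\kappa p\bar p$ into the interior of $\mathcal{N}$. It then sends $\kappa p'\bar p$ into $\mathcal{N}$ for all $p'\in R_n$ near $p$. As $\kappa\approx_m\emptyset$, we get $p'\bar p\approx_{2n+3m}\emptyset$, and so
\[p\approx_{3n+3m}p'\bar p\,p\approx_{3n+3m}p'.\]
The equivalence classes in $R_n$ are thus open, hence also closed.
\end{proof}

\begin{proposition}\label{bounded_length}
For every $n$ there is an integer $N(n)$ such that any two tuples $u,v$ of length at most $n$ with $\tmu(u)=\tmu(v)$ satisfy $u\approx_{N(n)}v$.
\end{proposition}

\begin{proof}
Let $p$ be a closed tuple of trivial class. Choose a path $p(s)$ in $G^{2|p|}$ from $p$ to $t^{|p|}$. The loop $\mu(p(s))^{-1}$ lifts to a loop in $\tilde G$. Hence there is a continuous map $H:[0,1]^2\to G$ with
\[H(s,1)=\mu(p(s))^{-1},\qquad H(s,0)=H(0,r)=H(1,r)=1.\]
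Let $\sigma$ be a local section of $\mu$ near $1$ with $\sigma(1)=\kappa$. For large $l$, let $w(s)$ be the concatenation of the tuples $\sigma\big(H(s,\frac{i-1}{l})^{-1}H(s,\frac il)\big)$ for $i=1,\dots,l$. Then $p(s)w(s)$ is a path of closed tuples from $p\kappa^l$ to $t^{|p|}\kappa^l$.

So $p\kappa^l$ lies in the component of a handlebody tuple. This remains true if we move $p$ in its component or increase $l$. As there are finitely many components, one value of $l$ serves for all $p$ of trivial class and length at most $2n$. By Lemma \ref{component}, all such $p$ satisfy $p\approx_{N'}\emptyset$ for some $N'\ge 2n$ depending only on $n$. Taking $p=u\bar v$, we obtain $u\approx_{N'+n}u\bar vv\approx_{N'+n}v$.
\end{proof}

\subsection{Tuples of arbitrary length}
We first show that a model tuple can absorb a short closed tuple at bounded cost.

\begin{lemma}\label{absorb}
For every $n$ there is a constant $C(n)$ such that, for every $\zeta\in\pi_1(G)$ and every closed tuple $p$ of length at most $n$,
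\[p\,q_\zeta\approx_{|q_\zeta|+C(n)}q_{\zeta'},\qquad\text{where }\zeta'=\tmu(p)\zeta.\]
\end{lemma}

\begin{proof}
Write $q_\zeta=r_if_j$ and $q_{\zeta'}=r_{i'}f_{j'}$. By (\ref{MW}), $|j-j'|$ is bounded in terms of $n$. We can therefore write $f_j=wuw'$ and $f_{j'}=wu'w'$ with $u$ and $u'$ of bounded length. Indeed, if $jj'>0$ this follows from the construction in \S\ref{models}, and otherwise both $j$ and $j'$ are bounded.

After moving closed blocks, the two tuples in the statement become $w\,(p\,r_i\,u)\,w'$ and $w\,(r_{i'}u')\,w'$. They have the same class, so their middle parts have the same $\tmu$. Apply Proposition \ref{bounded_length} to these middle parts.
\end{proof}

\begin{theorem}\label{stabilization}
There is an integer $k_0=k_0(G)$ with the following property. Let $p$ and $q$ be closed tuples of the same length and the same class, with $p$ dense. Then $q\,t^{k_0}$ lies in the orbit closure of $p\,t^{k_0}$. In particular, if $q$ is also dense, then $p\,t^{k_0}\sim q\,t^{k_0}$.
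\end{theorem}

\begin{proof}
We claim that there is a constant $k'\ge m$, depending only on $G$, such that every closed tuple $p$ of length $n$ and class $\zeta$ satisfies
\begin{equation}\label{normal_form}
p\approx_{n+k'}q_\zeta.
\end{equation}

Write $p=u_1\cdots u_n$ as a string of handles. For $0\le i\le n$, use Lemma \ref{width} to choose a tuple $v_i$ of length $\ell$ such that $P_i=u_1\cdots u_iv_i$ is closed, taking $v_0=v_n=t^\ell$. The complementary tuple $\bar v_iu_{i+1}\cdots u_n$ is then closed as well. Let $\zeta^{(i)}$ be its class, so that $\tmu(P_i)\zeta^{(i)}=\zeta$. By (\ref{MW}) and (\ref{model_length}) we have $|q_{\zeta^{(i)}}|\le n-i+\ell+C$, and hence
\begin{equation}\label{budget}
|P_i|+|q_{\zeta^{(i)}}|\le n+2\ell+C\qquad\text{for all }i.
\end{equation}

The tuple $p_i=\bar v_{i-1}u_iv_i$ is closed, has length $2\ell+1$, and satisfies $\tmu(p_i)\zeta^{(i)}=\zeta^{(i-1)}$. Moreover, $P_{i-1}p_i$ is obtained from $P_i$ by inserting $v_{i-1}\bar v_{i-1}$. By Lemmas \ref{moves} and \ref{absorb},
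\[P_i\,q_{\zeta^{(i)}}\approx_{n+k'}P_{i-1}\,p_i\,q_{\zeta^{(i)}}\approx_{n+k'}P_{i-1}\,q_{\zeta^{(i-1)}},\]
where (\ref{budget}) allows $k'$ to be chosen independently of $p$, $n$ and $i$. This chain leads from $P_nq_{\zeta^{(n)}}=p\,t^\ell$ to $P_0q_{\zeta^{(0)}}=t^\ell q_\zeta$, which proves (\ref{normal_form}).

Put $k_0=k'+m$ and let $p,q$ be as in the statement. By Lemma \ref{slide} and (\ref{normal_form}),
\[p\,t^{k_0}\sim\kappa\,p\,t^{k'}\sim\kappa\,q\,t^{k'}.\]
If $\kappa'$ is any dense handlebody tuple of length $m$, then $\kappa t^m\sim\kappa\kappa'\sim\kappa't^m$. So the orbit closure of $p\,t^{k_0}$ contains $\kappa'q\,t^{k'}$. Letting $\kappa'$ tend to $t^m$ completes the proof.
\end{proof}

\section{Correcting an almost trivial handle}

The results so far need handles with one entry exactly equal to the identity. The purpose of this section is to produce them from an open condition. Call a tuple \emph{compressible} if one of its handles has the form $(1,d)$.

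\begin{proposition}\label{correction}
There is an open set $\mathcal{U}$ of tuples of length $m+2$, whose closure contains $\kappa t^2$, such that for every $u\in\mathcal{U}$:
\begin{enumerate}
\item the orbit closure of $u$ contains a compressible tuple;
\item $u$ is a limit of tuples whose orbits contain a compressible tuple.
\end{enumerate}
\end{proposition}

Part (1) is proved by contraction. Part (2) uses an invariant cone field, a standard device in hyperbolic dynamics.

\subsection{The linearization}
Write a tuple of length $m+2$ as $x\,(c_1,d_1)(c_2,d_2)$ with $x\in G^{2m}$. Near $\kappa t^2$, we use a chart for $x$ and exponential coordinates for $c=(c_1,c_2)$ and $d=(d_1,d_2)$, and we put $y=(x,d)$. We give $\g$ the Euclidean norm defined by $B$ and a Cartan involution, and $\g^2$ the maximum norm. The $B$-adjoint $A^*$ of an endomorphism $A$ of $\g$ then has the same norm as $A$.

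Let $Z$ be the submanifold where $c_1$ and $c_2$ are the identity. Let $\mathcal{H}$ be the group of mapping classes which preserve $Z$ and do not change $x$ on $Z$. Along $Z$, the derivative of $\varphi\in\mathcal{H}$ has the triangular form
\begin{equation}\label{triangular}
\delta c'=M\,\delta c,\qquad\delta x'=\delta x+(*)\,\delta c,\qquad\delta d'=D\,\delta d+(*)\,\delta x+(*)\,\delta c.
\end{equation}

Let $\mathfrak{A}$ be the associative algebra generated by $\ad\g$. It contains the identity, which is the Casimir operator. Since $\g$ is simple, $\mathfrak{A}Y=\g$ for every $Y\ne0$. By compactness of the unit sphere, there is a constant $C_0\ge1$ such that
\begin{equation}\label{C0}
\text{if }|Y_1|\le|Y_2|,\text{ then }Y_1=AY_2\text{ for some }A\in\mathfrak{A}\text{ with }\|A\|\le C_0.
\end{equation}
Fix the constants
\[C_1=C_0+4,\qquad Q=4C_1,\qquad\Lambda=8Q,\qquad\theta=\frac1{10\Lambda}.\]
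For $A\in\mathfrak{A}$ put
\[M_A=\begin{pmatrix}\Lambda&-\Lambda A\\0&\Lambda^{-1}\end{pmatrix},\qquad D_A=(M_A^*)^{-1}=\begin{pmatrix}\Lambda^{-1}&0\\ \Lambda A^*&\Lambda\end{pmatrix}.\]

\begin{lemma}\label{linear}
For every $A\in\mathfrak{A}$, there are elements of $\mathcal{H}$ which fix all tuples $x\,t^2$ and whose blocks $(M,D)$ at $\kappa t^2$ are arbitrarily close to $(M_A,D_A)$.
\end{lemma}

\begin{proof}
We use two kinds of elements of $\mathcal{H}$, all of which fix the tuples $x\,t^2$.

The first kind involves only the last two handles: their exchange (\ref{swap}), and the slide of Lemma \ref{slide} which replaces $d_2$ by $d_2d_1$ on $Z$. At $t^2$, the derivative of a mapping class is given by its action on homology, which is symplectic. So these two moves generate all $M\in\mathrm{GL}(2,\Z)$, with $D=(M^*)^{-1}$.

For the second kind, let $\gamma$ be a word in the entries of $x$, and put $h=\gamma(x)$. Along $Z$, the slide $S_\gamma$ of the handle $(c_1,d_1)$ acts by $d_1\mapsto d_1h$ and $\delta c_1\mapsto\Ad(h^{-1})\delta c_1$. The square of (\ref{rot}) acts by $d_1\mapsto d_1^{-1}$ and $\delta c_1\mapsto-\Ad(d_1)\delta c_1$. Perform these two moves in this order, and then both again. The result acts on $Z$ by $d_1\mapsto h^{-1}d_1h$, and at $x\,t^2$ it has $M=D=\diag(\Ad h^{-1},1)$. Again $D=(M^*)^{-1}$.

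Let $\mathcal{M}$ be the closure of the group generated by all these matrices $M$ at $\kappa t^2$. Since $\kappa$ is dense, $\mathcal{M}$ contains $\diag(\Ad h,1)$ for all $h\in G$. By conjugation, it contains the upper and lower elementary matrices with off-diagonal entry $\Ad h$. It therefore contains those with off-diagonal entry in the closed additive group generated by $\Ad G$. This additive group is a ring, and it contains $\ad X=\lim n(\Ad\exp(X/n)-1)$ for all $X\in\g$, so it contains $\mathfrak{A}$. Hence $\mathcal{M}$ contains $\mathrm{SL}(2,\R)$ and all the matrices $M_A$.
\end{proof}

\begin{lemma}\label{step}
There are a closed coordinate ball $\mathcal{X}$ centered at $\kappa$, a norm $|y|=\max(K|x|,|d|)$ with $K\ge1$, and constants $r,\varepsilon_0>0$ and $L\ge1$ with the following property. Let $y=(x,d)$ with $x\in\mathcal{X}$ and $|d|\le r$, and let $A\in\mathfrak{A}$ with $\|A\|\le C_0$. Then there is a mapping class $\varphi$ such that:
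\begin{enumerate}
\item $\varphi(x,d,0)=(x,d^{\circ},0)$ with $|d^{\circ}|\le r/2$;
\item at every point $(\hat y,c)$ with $|\hat y-y|\le\varepsilon_0$ and $|c|\le\varepsilon_0$, the derivative of $\varphi$ satisfies
\begin{equation}\label{estimates}
\begin{aligned}
|\delta c'-M_A\delta c|&\le2\theta|\delta c|+L|c|\,|\delta y|,\\
|\delta y'|&\le C_1\Lambda|\delta y|+L|\delta c|.
\end{aligned}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{linear} and compactness, there is a finite set $\mathcal{F}_0\subset\mathcal{H}$ of elements fixing all $x\,t^2$, whose blocks at $\kappa t^2$ approximate every $(M_A,D_A)$ with $\|A\|\le C_0$ to within $\theta/3$. If $\mathcal{X}$ and $r$ are small, the approximation holds to within $\theta/2$ at all points $(y,0)$ under consideration. The images of these points have $|d|\le C'r$, with $C'$ independent of $r$.

We now bring $d$ back. By Lemma \ref{slide} and (\ref{swap}), for any two words $\gamma_1,\gamma_2$ in $x$ there is an element of $\mathcal{H}$ which acts along $Z$ by
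\[d_i\mapsto d_i\gamma_i(x),\qquad\delta c_i\mapsto\Ad(\gamma_i(x)^{-1})\delta c_i.\]
Since $\kappa$ is dense, finitely many such elements, with all $\gamma_i(\kappa)$ within $O(r)$ of the identity, suffice to move any $d$ with $|d|\le C'r$ into the ball $|d|\le r/3$ when $x=\kappa$. After shrinking $\mathcal{X}$, they move it into the ball $|d|\le r/2$ for all $x\in\mathcal{X}$, and their blocks $M$ and $D$ are within $O(r)$ of the identity.

Fix $r$ small and compose these elements with those of $\mathcal{F}_0$. We obtain a finite set $\mathcal{F}\subset\mathcal{H}$ such that, for all $y$ and $A$, some $\varphi\in\mathcal{F}$ satisfies (1) together with $\|M-M_A\|\le\theta$ and $\|D\|\le(C_0+2)\Lambda$ at $(y,0)$.

The pairs $(\varphi,y)$ with $\varphi\in\mathcal{F}$ satisfying (1) form a compact set. Choose $K$ so large that, on this set, the block from $\delta x$ to $\delta d'$ in (\ref{triangular}) has norm at most $1$ for the new norm. The estimates (\ref{estimates}) now follow by continuity, for small $\varepsilon_0$ and large $L$. The factor $|c|$ appears because $\partial c'/\partial y$ vanishes on $Z$.
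\end{proof}

\subsection{The contraction argument}
Choose $\varepsilon>0$ so small that
\[3L\varepsilon\le\varepsilon_0,\qquad L\varepsilon\le r/2,\qquad 3L^2\varepsilon\le\theta,\]
and that $4L\varepsilon$ is less than the radius of $\mathcal{X}$. Let $\mathcal{U}$ be the set of tuples with $x$ in the open ball about $\kappa$ of half the radius of $\mathcal{X}$, with $|d|<r$, and with $|c_1|<|c_2|<\varepsilon$. It is open and has $\kappa t^2$ in its closure.

\begin{proof}[Proof of Proposition \ref{correction}(1)]
Starting from $u_0=u$, we define $u_{n+1}=\varphi_n(u_n)$ inductively. Given $u_n=(y,c)$ with $|c_1|<|c_2|<\varepsilon$, choose $A$ by (\ref{C0}) with $Ac_2=c_1$, and let $\varphi_n$ be given by Lemma \ref{step}. Integrating (\ref{estimates}) from $(y,0)$ to $(y,c)$, we see that $u_{n+1}=(y',c')$ satisfies
\[|c'-(0,\Lambda^{-1}c_2)|\le2\theta|c_2|,\qquad|y'-(x,d^{\circ})|\le L|c|.\]
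Thus $|c_1'|<|c_2'|\le(2/\Lambda)|c|$ and $|d'|\le r$. By induction,
\begin{equation}\label{decay}
|c(u_n)|\le\varepsilon(2/\Lambda)^n.
\end{equation}
The total displacement of $x$ is at most $2L\varepsilon$, so $x$ stays in $\mathcal{X}$ and the process never stops. The sequence $u_n$ remains in a compact set, and each of its limit points lies in $Z$.
\end{proof}

\subsection{The perturbation argument}

\begin{proof}[Proof of Proposition \ref{correction}(2)]
Keep the mapping classes $\varphi_n$ chosen above. Fix $N\ge1$ and put $r_N=2\varepsilon(4/\Lambda^2)^N$. For $s\in\g$ with $|s|\le r_N$, let $u_0(s)$ be obtained from $u$ by adding $s$ to the coordinate $c_1$, and set $u_{n+1}(s)=\varphi_n(u_n(s))$. We claim that for $n\le N$ the derivative of $u_n(s)$ in any direction $\delta s$ satisfies
\begin{equation}\label{cone}
\Big(\frac\Lambda2\Big)^n|\delta s|\le|\delta c_1|\le(2\Lambda)^n|\delta s|,\qquad|\delta c_2|\le\frac{|\delta c_1|}{4C_0},\qquad|\delta y|\le LQ^n|\delta c_1|.
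\end{equation}

This is clear for $n=0$. Assume it for some $n<N$. Integrating in $s$, and using (\ref{decay}) and $(2\Lambda)^nr_N\le2\varepsilon(8/\Lambda)^N=2\varepsilon Q^{-N}$, we find
\[|c(u_n(s))|\le3\varepsilon Q^{-n},\qquad|y(u_n(s))-y(u_n)|\le2L\varepsilon.\]
So (\ref{estimates}) applies at $u_n(s)$, and there $L|c|\,|\delta y|\le3L^2\varepsilon|\delta c_1|\le\theta|\delta c_1|$. It follows that
\begin{align*}
|\delta c_1'-\Lambda\delta c_1|&\le\Big(\frac\Lambda4+3\theta\Big)|\delta c_1|\le\frac\Lambda2|\delta c_1|,\\
|\delta c_2'|&\le\Big(\frac1{4C_0\Lambda}+3\theta\Big)|\delta c_1|\le\frac1{4C_0}\cdot\frac\Lambda2|\delta c_1|,\\
|\delta y'|&\le\big(C_1\Lambda LQ^n+L\big)|\delta c_1|\le LQ^{n+1}\cdot\frac\Lambda2|\delta c_1|.
\end{align*}
The first line gives $\frac\Lambda2|\delta c_1|\le|\delta c_1'|\le2\Lambda|\delta c_1|$, and (\ref{cone}) follows for $n+1$.

By (\ref{cone}), the map $s\mapsto c_1(u_N(s))$ is a local diffeomorphism on the ball $|s|\le r_N$, and it expands every tangent vector by at least $(\Lambda/2)^N$. Lifting straight segments, we see that its image contains the open ball of radius $r_N(\Lambda/2)^N=2\varepsilon(2/\Lambda)^N$ about $c_1(u_N)$. By (\ref{decay}), this ball contains $0$. Hence $u_N(s)$ is compressible for some $|s|\le r_N$. Since $r_N\to0$, the proof is complete.
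\end{proof}

\section{Classification theorems}

\subsection{Orbit closures over a fixed surface}
With $k_0$ as in Theorem \ref{stabilization}, set
\[k=m+k_0(m+2).\]
Let $\Sigma$ have genus $g$. Recall that $\Omega(\Sigma,\zeta)\subset R_g$ consists of the representations of class $\zeta$ whose orbit closure contains a tuple $p\,t^k$ with $p$ dense. All of them are dense, since this is an open and invariant condition. We write $\Omega(\Sigma)$ for the union of these sets over $\zeta$. The tuple $\kappa q_\zeta$, padded with trivial handles, shows that $\Omega(\Sigma,\zeta)$ is nonempty whenever $\frac12|\tau(\zeta)|\le g-k-m-C$. This is the whole Milnor--Wood range up to a constant.

\begin{theorem}\label{minimal}
Suppose that $\Omega(\Sigma,\zeta)$ is nonempty. Then it is open, and all its points have the same orbit closure. This closure contains $q\,t^{k_0}$ for every closed tuple $q$ of length $g-k_0$ and class $\zeta$. If $G$ has a compact Cartan subgroup, then $\Mod(\Sigma)$ acts ergodically on $\Omega(\Sigma,\zeta)/G$.
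\end{theorem}

\begin{proof}
By assumption there is a dense closed tuple $p\,t^k$ of length $g$ and class $\zeta$. Let $\mathcal{C}$ be its orbit closure. By Theorem \ref{stabilization}, $\mathcal{C}$ contains all the tuples $q\,t^{k_0}$ of the statement, and it is the orbit closure of each dense one.

Let $\mathcal{W}\subset R_g$ be the open set of closed tuples of class $\zeta$ of the form
\[\rho=v\,u_1\cdots u_{k_0}\,w,\qquad v\text{ dense of length }m,\quad u_i\in\mathcal{U}.\]
It is nonempty. Indeed, in $\kappa(\kappa t^2)^{k_0}p$ we can move each block $\kappa t^2$ slightly into $\mathcal{U}$, and then restore the relation $\mu=1$ by moving the first block, at which $\mu$ is a submersion.

Let $\rho\in\mathcal{W}$. By Proposition \ref{correction}(1), its orbit closure contains a tuple $v\,u_1'\cdots u_{k_0}'\,w$ with every $u_i'$ compressible. Since $v$ is dense, Lemma \ref{slide} shows that this tuple has the same orbit closure as a dense tuple with $k_0$ trivial handles, namely $\mathcal{C}$. So the orbit closure of $\rho$ contains $\mathcal{C}$.

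Conversely, by Proposition \ref{correction}(2) we can perturb each $u_i$ arbitrarily little so that its orbit contains a compressible tuple, and restore the relation by perturbing $v$. For the same reason as before, the perturbed tuple has orbit closure $\mathcal{C}$. Hence $\rho\in\mathcal{C}$.

Thus every point of $\mathcal{W}$ has orbit closure $\mathcal{C}$, and in particular lies in $\Omega(\Sigma,\zeta)$. On the other hand, the orbit closure of any point of $\Omega(\Sigma,\zeta)$ contains $\mathcal{C}$, so the orbit itself meets the open set $\mathcal{W}\subset\mathcal{C}$. Therefore $\Omega(\Sigma,\zeta)=\Mod_g\cdot\mathcal{W}$, which proves all but the last assertion.

For ergodicity we follow the method of \cite{Goldman97}, \cite{GX}. If $G$ has a compact Cartan subgroup, the exponentials of the small regular elliptic elements of $\g$ form a nonempty open set $O\subset U$. The identity component of the centralizer of $h\in O$ is a compact torus containing $\exp(\R\log h)$, and almost every $h\in O$ generates a dense subgroup of this torus.

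Apply Proposition \ref{span} at $p\,t^k$ with this $O$, and let $\beta$ be one of finitely many words whose twist flows span. In the coordinates of \S\ref{flows}, the torus of $b_g$ acts freely by $a_g\mapsto a_gz$, and the Dehn twist along $\beta$ is the translation by $b_g$. Evaluation at $\beta$ is a submersion near $p\,t^k$, so this translation is ergodic on almost every torus orbit passing near that point. By Fubini's theorem, a bounded measurable invariant function on $\Omega(\Sigma,\zeta)/G$, extended by zero, is therefore invariant almost everywhere under the twist flow along $\beta$ near $p\,t^k$.

As a distribution, the function is then annihilated by vector fields which span the tangent space. So it is almost everywhere constant on a neighborhood of $p\,t^k$. The translates of this neighborhood cover $\Omega(\Sigma,\zeta)/G$, because every orbit is dense.
\end{proof}

\subsection{Passing to finite covers}
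Realize $\Gamma=\pi_1(\Sigma)$ as a cocompact Fuchsian group acting on $S^1=\partial\mathbb{H}^2$. The next lemma says that the dynamics of an element on the circle and its approximate image under a dense representation can be prescribed independently.

\begin{lemma}\label{independent}
Let $\rho:\Gamma\to G$ be dense, let $O\subset G$ be open and nonempty, and let $I^+,I^-\subset S^1$ be nonempty open intervals. Then there is $\gamma\in\Gamma$ with $\rho(\gamma)\in O$ and $\gamma(S^1\setminus I^-)\subset I^+$.
\end{lemma}

\begin{proof}
Choose distinct elements $\alpha_j\in\Gamma$ with $\rho(\alpha_j)\to1$. After passing to a subsequence, there are points $\alpha^\pm\in S^1$, possibly equal, such that $\alpha_j\to\alpha^+$ locally uniformly on $S^1\setminus\{\alpha^-\}$. Conjugating the whole sequence by a fixed high power of a suitable element of $\Gamma$, we can place both points $\alpha^\pm$ in any given open interval, and we still have $\rho(\alpha_j)\to1$.

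Pick $\gamma_0$ with $\rho(\gamma_0)\in O$, and open intervals $J^\pm\subset I^\pm$ with $\gamma_0J^-\cap J^+=\emptyset$. Take two sequences $\alpha_j,\beta_j$ as above with $\alpha^\pm\in J^+$ and $\beta^\pm\in J^-$. Since $\gamma_0\beta^+\ne\alpha^-$, the maps $\alpha_j\gamma_0\beta_j$ converge to $\alpha^+$ uniformly on $S^1\setminus I^-$. Their images under $\rho$ converge to $\rho(\gamma_0)$, so any large $j$ will do.
\end{proof}

\begin{theorem}\label{virtual}
A representation $\rho:\pi_1(\Sigma)\to G$ is dense if and only if its pullback to some finite cover $\Sigma'$ lies in $\Omega(\Sigma')$. The same then holds for every finite cover of $\Sigma'$.
\end{theorem}

\begin{proof}
The condition is sufficient because $\Omega(\Sigma')$ consists of dense representations. Suppose that $\rho$ is dense. Put $n=m+k(m+2)$, and let $\mathcal{V}\subset G^{2n}$ be the nonempty open set of tuples $v\,u_1\cdots u_k$ with $v$ dense of length $m$ and $u_i\in\mathcal{U}$.

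Let $Y$ be the oriented surface of genus $n$ with one boundary component. Cutting $Y$ along the arcs dual to a standard basis of $\pi_1(Y)$ gives a disk with $4n$ paired sides. Choose $4n$ intervals in $S^1$ with disjoint closures and in the same cyclic order as these sides. By Lemma \ref{independent}, there are $2n$ elements of $\Gamma$ which pair these intervals in Schottky fashion, and whose images under $\rho$ form a tuple in $\mathcal{V}$. They freely generate a subgroup $\Gamma_Y$. The surface $\Gamma_Y\backslash\mathbb{H}^2$ is obtained from a disk by the same side pairing as $Y$. Its compact core is therefore a copy of $Y$, with the chosen elements as a standard basis.

By P.~Scott's theorem \cite{Scott}, a compact subset of the cover associated to a finitely generated subgroup of $\Gamma$ embeds in an intermediate finite cover. So the core embeds in a finite cover $\Sigma'$. Our basis extends to a standard generating system of $\pi_1(\Sigma')$, in which the pullback of $\rho$ begins with a tuple in $\mathcal{V}$. By Proposition \ref{correction}(1) and Lemma \ref{slide}, its orbit closure contains a dense tuple with $k$ trivial handles. It thus lies in $\Omega(\Sigma')$.

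It remains to check that membership in $\Omega$ is preserved by pullback. Let $\rho\circ\alpha_j\to\rho_\infty$, where $\alpha_j\in\Aut^+(\Gamma)$ and $\rho_\infty$ is dense with $k$ trivial handles. Let $\Gamma'<\Gamma$ have finite index. There are finitely many subgroups of that index, so we may assume that $\Gamma''=\alpha_j^{-1}(\Gamma')$ does not depend on $j$. The automorphisms $\alpha_j\alpha_1^{-1}$ preserve $\Gamma'$, so the orbit closure of $\rho|_{\Gamma'}$ contains $\rho_\infty|_{\Gamma''}\circ\alpha_1^{-1}$. This representation is dense, since $G$ is connected. It has $k$ trivial handles, since a connected finite cover of a surface of genus $k$ has genus at least $k$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\rho_i:\pi_1(\Sigma_i)\to G$, $i=1,2$, be dense representations of closed oriented surfaces of genus at least $2$. Then $T(\rho_1)/\chi(\Sigma_1)=T(\rho_2)/\chi(\Sigma_2)$ if and only if there are orientation preserving finite coverings $\Sigma'\to\Sigma_i$ such that the two pullbacks have the same $\Mod(\Sigma')$-orbit closure. In this case, the coverings can be chosen so that both pullbacks lie in the interior of this orbit closure.
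\end{theorem}

\begin{proof}
The Toledo invariant is constant on orbit closures, and the ratio $T/\chi$ is unchanged by finite covers. This gives one implication.

Conversely, suppose that the ratios agree. Pass to covers of the same genus and identify them by an orientation preserving homeomorphism. We may thus assume that $\Sigma_1=\Sigma_2$ and $T(\rho_1)=T(\rho_2)$. Then $o(\rho_1)o(\rho_2)^{-1}$ lies in the finite group $\ker\tau$. By Theorem \ref{virtual}, there is a cover $\Sigma'$, of degree divisible by the order of $\ker\tau$, on which both pullbacks lie in $\Omega(\Sigma')$. A cover of degree $d$ raises the class to the power $d$, so the two pullbacks have the same class $\zeta$. They therefore both lie in $\Omega(\Sigma',\zeta)$, and Theorem \ref{minimal} completes the proof.
\end{proof}

\section{Higgs fields and discreteness}

Let $\mathcal{E}(\rho)$ be the infimum of the Dirichlet energy of smooth $\rho$-equivariant maps from the universal cover of $\Sigma$ to the symmetric space of $G$, taken over all complex structures on $\Sigma$. For reductive $\rho$ and a fixed complex structure, the minimum is attained by a harmonic map \cite{Corlette}, and it is a constant multiple of $\|\Phi\|_{L^2}^2$.

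If $G$ is Hermitian, $T(\rho)$ is a fixed multiple of the integral of the pullback of the K\"ahler form. We scale the metric so that the two agree. Then $\mathcal{E}(\rho)\ge|T(\rho)|$, with equality whenever there is an equivariant holomorphic or antiholomorphic map. In particular, equality holds for the tuples $f_j$ of \S\ref{models}.

\begin{corollary}\label{energy}
Every dense representation has a finite cover on which its pullback $\rho'$ satisfies $\mathcal{E}(\rho')=|T(\rho')|$. Hence a Zariski dense representation with $\mathcal{E}>|T|$ on every finite cover has discrete image.
\end{corollary}

\begin{proof}
By Theorem \ref{virtual}, choose a cover $\Sigma'$, of genus $g'$ and of degree divisible by the index of $\langle\zeta_0\rangle$, such that $\rho'\in\Omega(\Sigma')$. Then $o(\rho')=\zeta_0^{\,j}$ for some $j$, where $j=0$ if $G$ is not Hermitian. This class is represented by a nonempty closed tuple of length $g'-k$, so (\ref{MW}) gives $|f_j|\le g'-k$. By Theorem \ref{minimal}, the orbit closure of $\rho'$ contains the connected sum
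\[\rho_\infty=f_j\,t^{\,g'-|f_j|}.\]

If $j=0$, this is the trivial representation and $\mathcal{E}(\rho_\infty)=0$. Otherwise, take the holomorphic or antiholomorphic equivariant map for $f_j$. With an arbitrarily small change of energy, we can make it constant on a small disk. We then attach the trivial handles inside this disk and extend the map by a constant. So in both cases $\mathcal{E}(\rho_\infty)=|T(\rho')|$.

The function $\mathcal{E}$ is invariant under the mapping class group. It is also upper semicontinuous, since a smooth equivariant map can be deformed $C^1$-continuously with the representation. Hence $\mathcal{E}(\rho')\le\mathcal{E}(\rho_\infty)=|T(\rho')|$.

Finally, the Lie algebra of the closure of a Zariski dense subgroup is an ideal of $\g$. Such a subgroup is therefore either discrete or dense.
\end{proof}

\vspace{2mm}
\noindent\textbf{Final overview}.

\begin{enumerate}
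\item The orientation preserving abstract commensurator of $\pi_1(\Sigma)$ acts on the direct limit of the character varieties of all finite covers, as it does on the direct limit of Teichm\"uller spaces in \cite{BNS}. By Theorem \ref{main}, this action is minimal on the dense representations with a given value of $T/\chi$.

\item For $G=\mathrm{Sp}(4,\R)$, the models of \cite{GW} and \cite{Kydonakis} in different exceptional components have the same Toledo invariant, yet their pullbacks to any finite cover lie in different components. Theorem \ref{main} shows that nothing of this kind can happen for dense representations. Moreover, by Theorem \ref{stabilization}, all closed tuples of a given length and class lie in a single orbit closure once $k_0+m$ trivial handles are attached: apply the theorem with $p=\kappa q$ for any one of them.

\item For a dense representation into $\mathrm{Sp}(4,\R)$ with $T\ge0$, Corollary \ref{energy} provides a fixed finite cover and a sequence of complex structures on it for which the corresponding Higgs bundles $(V,\beta,\gamma)$ satisfy $\|\beta\|_{L^2}\to0$. For a non-Hermitian group, the whole Higgs field tends to zero in $L^2$.

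\item Our argument gives no bound on the degree of the covers in terms of $\Sigma$ and $G$ alone. For groups without a compact Cartan subgroup, it proves minimality on $\Omega(\Sigma,\zeta)$ but not ergodicity.
\end{enumerate}

\end{document}
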